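# Regularizing piecewise projective groups one element at a time, and a Burnside group of interval exchanges

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cornulier proved that a group of piecewise projective transformations of the circle is conjugate to a group of automorphisms of a projective curve if its elements have a uniformly bounded number of singularities. For finitely generated groups we remove the uniformity. It suffices to test each cyclic subgroup separately, except for exactly one obstruction: an infinite minimal set on which the group acts as a torsion group. The obstruction never occurs for homeomorphisms. It does occur in general: we construct an infinite torsion group of interval exchanges, generated by three involutions and of intermediate growth.

## 1. Introduction

Let $X=\mathbb R/\mathbb Z$. Let $G$ be the group of piecewise projective transformations of $X$ with finitely many pieces, taken modulo finite sets. Discontinuities and orientation reversals are allowed. The group $G$ contains the piecewise affine group and the group IET of interval exchanges. Write $\nu(g)$ for the number of *singular points* of $g$, that is, points near which $g$ is not a projective local diffeomorphism.

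A subgroup $H\le G$ is *regularizable* if a piecewise projective bijection conjugates it to a group of automorphisms of a finitely-charted projective curve, possibly disconnected.

### Previous results

In this setting, Cornulier's regularization theorem and its companion for powers read as follows [C, Corollaries 6.4 and 6.10].

**(C1)** $H$ is regularizable if and only if $\sup_H\nu<\infty$. If $H$ is piecewise affine, the curve can then be taken affine.

**(C2)** For every $g\in G$ there is an integer $m\ge0$ with $\nu(g^n)=m|n|+O(1)$.

In particular, $H$ is regularizable when $(G,H)$ has relative Property FW [C, Theorems 1.4 and 1.6]. Lodha, Matte Bon and Triestino [LMT] independently proved a smoothing theorem for homeomorphisms, also based on a uniform bound. Results on single interval exchanges and affine interval exchanges are in [No, DFG1, GL].

The passage from individual elements to finitely generated groups is known for plane Cremona groups, where the bounded quantity is the degree [LPU]. That proof and its extension [K] concern restricted products over a base on which the group acts by global projective maps. They do not apply to piecewise actions.

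### New results

Let $\bar X$ be the set of *half-points* $x^+,x^-$, for $x\in X$. Give it the topology generated by the arcs $[x^+,y^-]$. It is compact and Hausdorff, its clopen sets are the finite unions of arcs, and $G$ acts on it by homeomorphisms.

A *Burnside set* for $H$ is an infinite minimal closed invariant set $M\subset\bar X$ such that the group $H|_M$ is a torsion group.

**Theorem A.** *A finitely generated subgroup $H\le G$ is regularizable if and only if*

* *(a) $\nu(h^n)=o(n)$ for each $h\in H$, and*
* *(b) $H$ has no Burnside set.*

*If (b) fails, then $H$ preserves an atomless probability measure on $X$ and has an infinite torsion quotient that embeds in IET.*

Condition (a) involves no uniformity in $h$. It holds, for example, if each pair $(G,\langle h\rangle)$ has relative Property FW.

**Corollary B.** *A subgroup $H\le G$ satisfying (a) is regularizable in each of the following cases.*

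1. *$H$ is finitely generated and consists of homeomorphisms.*
2. *$H$ is finitely generated, and either has no infinite torsion quotient or preserves no atomless probability measure.*
3. *$H$ acts minimally on $\bar X$ and has an element of infinite order.*

By (C1), the regularization is affine when $H$ is piecewise affine. Condition (b) cannot be dropped, even if (a) is strengthened to a uniform power saving.

**Theorem C.** *IET contains an infinite torsion group $\Gamma$ generated by three involutions. There are $\beta<1$ and $K$ such that $\nu(g)\le Km^\beta$ for all $g\in\Gamma$ of word length at most $m$. The group $\Gamma$ has intermediate growth and is not regularizable.*

This answers the general Burnside problem for IET in the negative. To my knowledge, neither an infinite finitely generated torsion group nor a group of intermediate growth was previously known to embed in IET.

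## 2. Preliminaries

We often use *Neumann's lemma* [Neu]: a group is not a finite union of cosets of subgroups of infinite index.

The function $\nu$ is symmetric and subadditive, and a piecewise projective change of model alters it by a bounded amount. So its boundedness can be checked on a finite-index subgroup, and separately on the members of a finite invariant clopen partition of $\bar X$.

We call $g$ singular or regular at $x^\pm$ according to its behaviour at $x$. Let $\operatorname{Sing}(g)$ be the set of singular half-points.

**Lemma 1.** *If $h$ is singular at $z$ and regular at $h^jz$ for all $j\ne0$, then $\nu(h^n)$ is unbounded. The same holds with "discontinuous" and "continuous" in place of "singular" and "regular".*

*Proof.* The map $h^n$ is singular (respectively discontinuous) at the $n$ distinct half-points $h^{-j}z$, $0\le j<n$. ∎

We need the following part of the classification of projective curves [C, Appendix A].

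**(C3)** The automorphism group of a connected finitely-charted projective curve is a Lie group with finitely many components. If the curve is a circle, then this group has a finite orbit, or its identity component is a transitive circle group, or the curve is a finite cover of $\mathbb P^1(\mathbb R)$.

By Schur's theorem applied to the adjoint representation, finitely generated torsion subgroups of these Lie groups are finite. Note also that an automorphism of a component of a model is trivial if it has infinitely many fixed points. Indeed, it has finitely many homographic pieces, so it is the identity on an arc, hence everywhere.

Suppose $\nu(g^n)=o(n)$. By (C1)–(C3), after replacing $g$ by a positive power and cutting at isolated fixed points, $\bar X$ splits into finitely many invariant clopen pieces of three kinds:

* pieces on which $g$ is the identity;
* *dissipative intervals*, which in a model are intervals on which $g$ acts as an automorphism without interior fixed points;
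* *circles of $g$*, which in a model are projective circles on which $g$ is an automorphism, and an irrational rotation for a smooth metric.

Call such a power *tidy*. Let $D(g)$ be the union of its dissipative intervals, including their ends. Let $U(g)$ be the union of $D(g)$ and its circles.

The circles are the infinite minimal sets of the tidy power, and the complement of $U(g)$ is the interior of its fixed set. So these clopen sets do not depend on the choices made, and they are equivariant under conjugation. Every nonzero power of a tidy element acts minimally on each of its circles.

## 3. The dissipative part

**Proposition 2.** *Let $H$ satisfy (a), and let $Y\subset\bigcup_{h\in H}D(h)$ be clopen and invariant. Then $\nu$ is bounded on $H|_Y$.*

We detect singularities by composing with a strong contraction, an idea also used in [LPU].

*Proof.* Concatenate the arcs of $Y$ into a circle and restrict everything to $Y$. By compactness, $Y=D(t_1)\cup\dots\cup D(t_k)$ with each $t_i$ tidy.

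The set $E$ of half-points with finite $H$-orbit consists of ends of dissipative intervals of the $t_i$, so it is finite. Passing to a finite-index subgroup and to powers of the $t_i$, assume that $H$ fixes $E$ pointwise.

At each $e\in E$ the group of germs is nontrivial. It is torsion-free, since it consists of increasing homographies with a common fixed point. Neumann's lemma gives a tidy $t\in H$ with nontrivial germ at every $e\in E$. Write $E=E_+\sqcup E_-$ according to whether $e$ is attracting or repelling for $t$. For $e\in E_\pm$, choose an arc $O_e$ with end $e$ on which $t^{\pm1}$ is a homography whose iterates shrink $O_e$ to $e$.

**Step 1: a degenerating sequence.** Let $\pi$ be the unitary representation on $L^2(Y)$ given by $\pi(g^{-1})\xi=|g'|^{1/2}\,\xi\circ g$, and put
$$\kappa(g)=\langle\pi(g)1,1\rangle=\int_Y|g'|^{1/2}.$$
For tidy $g$, choose $n_j\to+\infty$ so that $g^{n_j}$ tends to the identity on all circles of $g$. Then $\pi(g^{n_j})$ converges weakly to the operator $Q_g$ of multiplication by the indicator of $Y\setminus D(g)$.

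We have $Q_{t_1}\cdots Q_{t_k}=0$. Taking limits one exponent at a time, we find for each $n$ an element $c_n=t_1^{m_1}\cdots t_k^{m_k}$ with $\kappa(c_n)<1/n$. An iterated limit of $\kappa(t^pc_nt^q)$ equals
$$\langle\pi(c_n)Q_t1,Q_t1\rangle\le\kappa(c_n).$$
So there are arbitrarily large $p,q$ for which $g_n=t^pc_nt^q$ has $\kappa(g_n)<1/n$. Since $c_n$ fixes $E$, taking $p,q$ large also ensures:

$(*)$ For $e\in E_\pm$, the map $g_n^{\pm1}$ is a single homography on $O_e$, and maps it to an arc with end $e$ and length less than $1/n$.

Shrink each $O_e$ slightly, so that $g_n^{\pm1}$ is regular on $O_e\setminus\{e\}$. By subadditivity, $\nu(g_n)$ is bounded.

**Step 2: contraction.** Pass to a subsequence along which the number of homographic pieces of $g_n$ is constant, and the endpoints of the pieces and of their images converge. We may also assume that each of the corresponding sequences of homographies either converges in $\mathrm{PGL}_2(\mathbb R)$, or converges to a constant locally uniformly off one point. On a piece with nondegenerate limit, the first case is excluded by $\kappa(g_n)\to0$.

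Hence there are finite sets $A_0,B_0\subset Y$ such that, for any neighbourhoods $U_0,V_0$ of them and all large $n$,
$$g_n(Y\setminus V_0)\subset U_0,\qquad \operatorname{Sing}(g_n)\subset V_0,\qquad \operatorname{Sing}(g_n^{-1})\subset U_0 .$$
Put $A=(A_0\cup E)\setminus E_-$ and $B=(B_0\cup E)\setminus E_+$. For any neighbourhoods $U,V$ of $A,B$ and all large $n$,
$$g_n(Y\setminus V)\subset U,\qquad \operatorname{Sing}(g_n)\subset V\cup E,\qquad \operatorname{Sing}(g_n^{-1})\subset U\cup E. \tag{1}$$
To see this, take $V_0=V\cup\bigcup_{E_+}O_e$ and $U_0=U\cup\bigcup_{E_-}O_e$. By $(*)$, for large $n$ we have $g_nO_e\subset U$ when $e\in E_+$, and $g_n^{-1}O_e\subset V$ when $e\in E_-$. This gives (1).

**Step 3: transverse elements.** Call $f\in H$ *transverse* if $fA\cap B=\varnothing$. We claim that then
$$|\operatorname{Sing}(f)|\le2(|A|+|B|).$$
Let $S=\operatorname{Sing}(f)\setminus(A\cup f^{-1}B)$. Choose $U,V$ so that $U$, $f^{-1}V$ and $S$ are pairwise disjoint. Choose $n$ satisfying (1), and put $h=g_nf$.

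For $z\in S$ we have $h^jz\in U$ when $j>0$, and $h^jz\in f^{-1}V$ when $j<0$. So the points of $S$ lie on distinct $h$-orbits. If $|S|>|A|+|B|$, the orbit of some $z\in S$ avoids $A\cup f^{-1}B$, a set containing $E$.

Then $f$ is singular at $h^jz$ only for $j=0$. The map $g_n$ is regular at every $fh^jz$. For $j\ge0$ this is because $fh^jz\notin V\cup E$, and for $j<0$ it is because $h^{j+1}z\notin U\cup E$. Lemma 1 now contradicts (a) and (C2). This proves the claim.

**Step 4.** Let $f\in H$ be arbitrary. For $(a,b)\in A\times B$, consider the sets
$$\{g:ga=b\}\quad\text{and}\quad\{g:fg^{-1}a=b\}.$$
If $a\in E$ they are empty, since $a$ is fixed by $H$ and $a\notin B$. Otherwise each is empty or a coset of a subgroup of infinite index. By Neumann's lemma there is $g$ such that both $g$ and $fg^{-1}$ are transverse. Step 3 then bounds $\nu(f)$ independently of $f$. ∎

## 4. The isometric part

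**Proposition 3.** *Let $H$ be countable and satisfy (a). Let $Y$ be an invariant clopen set that is a union of circles of elements of $H$ and meets no $D(h)$. Then $\nu$ is bounded on $H|_Y$.*

### Reductions

Cover $Y$ by finitely many circles $C_i$. For a finite-index subgroup $H'$, any two of the open sets $H'C_i$ are equal or disjoint, and each is $H'$-minimal. Choose $H'$ maximizing the number of distinct such sets, as in the unfragmentability argument of [DFG2]. Restricting to one of them, we may assume that $H$ acts faithfully on $Y$ and that

$(**)$ every finite-index subgroup of $H$ acts minimally on $Y$.

Let $C\subset Y$ be a circle of a tidy element $s$, with its invariant length measure. Every $h\in H$ preserves length on $C\cap h^{-1}C$. Otherwise $h$ or $h^{-1}$ strictly contracts some closed arc $J\subset C$ onto an arc of $C$. Composing with a power of $s$ gives an element that contracts $J$ into its own interior. That element has a dissipative interval meeting $Y$, contrary to hypothesis.

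The measure therefore extends to an invariant measure on $Y=HC$, which is finite by compactness. Use it as arc length. Then $H$ acts by piecewise isometries. By unique ergodicity, each tidy element acts isometrically on its circles.

**Lemma 4.** *Every finite subset of $Y$ has a neighbourhood containing the support of no nontrivial element of $H$.*

*Proof.* Suppose not. For some $k$, the tuples $(z_1,\dots,z_k)$ whose underlying set violates the statement form a nonempty closed invariant subset of $Y^k$. Let $\mathcal M$ be a minimal closed invariant subset of it.

**Step 1: a vector field.** Take a tidy $s$ with a circle in $Y$. After replacing $s$ by a power, the closure $T$ of $\langle s\rangle$ in the product of the rotation groups of its circles is a torus.

An element $v\in\operatorname{Lie}(T)$ is a vector field on $Y$. It vanishes off the circles of $s$, and its velocity on the $i$-th circle is a linear form $\chi_i(v)$. Choose $v\neq0$ so that $|\chi_i(v)|=|\chi_j(v)|$ only when $\chi_i=\pm\chi_j$. Normalize its maximal speed to be $1$.

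Let $W$ be the union of the circles of speed $1$. Orient $W$ by $v$, and orient the remaining arcs of $Y$ arbitrarily. Thus $v$ is a locally constant function, equal to $1$ on $W$ and of modulus less than $1$ elsewhere.

By the choice of $v$, the group $T$ acts on $W$ through the unit speed flow $z\mapsto z+x$, which is therefore periodic. So the lengths of the circles of $W$ are integer multiples of some $L>0$. Moreover $s$ acts on $W$ by $z\mapsto z+\alpha$, with $\alpha/L$ irrational.

Define the *label* $\ell(z)\in\ell^\infty(H)$ of $z\in Y$ by
$$\ell(z)_h=(h^*v)(z)=h'(z)\,v(hz),\qquad\text{where }h'(z)=\pm1 .$$
By minimality, $\|\ell(z)\|_\infty=1$. We have $\ell(gz)_h=g'(z)\ell(z)_{hg}$. If $g$ preserves $W$ and $z\in W$, then $g'(z)=\ell(z)_g$. Hence
$$gW=W,\quad y,z\in W,\quad \ell(y)=\ell(z)\quad\Longrightarrow\quad\ell(gy)=\ell(gz). \tag{2}$$

**Step 2: on $\mathcal M$ we have $\ell(z_i)=\pm\ell(z_j)$.** Suppose otherwise, so that these two labels are linearly independent. Let $\mathcal N\subset Y^2$ be the projection of $\mathcal M$ to the coordinates $i,j$; it is minimal. Choose $h_1,h_2$ such that the vectors $(\ell(z_i)_{h_r},\ell(z_j)_{h_r})$, $r=1,2$, span $\mathbb R^2$. Choose arcs $J\ni z_i$ and $J'\ni z_j$, each of which is mapped by each $h_r$ isometrically into a circle of $s$ or into the fixed set of $s$.

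By minimality, finitely many translates of $\{h:(hz_i,hz_j)\in J\times J'\}$ cover $H$. All orbits in $Y$ are infinite. So by Neumann's lemma, $\mathcal N$ contains a point of $J\times J'$ neither of whose coordinates is an end of the corresponding arc.

Near this point, the flows of $h_1^*v$ and $h_2^*v$ act for short times by translations in independent directions. These translations are approximated by elements $h_r^{-1}s^nh_r$. Thus $\mathcal N$ contains a rectangle.

Being minimal, $\mathcal N$ is then clopen, so it is a finite union of rectangles. Its fibres over points of $Y$ form a finite invariant family of nonempty clopen sets. By $(**)$ each of them equals $Y$. So $\mathcal N=Y^2$, which is not minimal because it contains the diagonal. This proves Step 2.

Now fix a tuple in $\mathcal M$ with $z_1\in W$. Looking at the coordinate $h=1$ of the labels, we see that all the $z_i$ lie in $W$ and have the same label. Let $N_\rho\neq1$ be the subgroup of elements of $H$ supported in $\bigcup_i(z_i+[-\rho,\rho])$. Fix $\rho_0$ so small that this union contains no circle of $W$.

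**Step 3: every nontrivial $u\in N_{\rho_0}$ reverses orientation somewhere.** Suppose that $u$ preserves orientation. It is the identity on an arc of each circle of $W$, so it has a discontinuity on $W$.

Compose an oriented local isometry $W\to\mathbb R/L\mathbb Z$ with a group homomorphism $\mathbb R/L\mathbb Z\to\mathbb Q$ sending $\alpha$ to $1$. Call the result *height*. The element $s$ raises height by $1$, and $u$ changes it by a bounded amount.

For large $n$, the map $s^nu$ raises height everywhere by more than the largest difference between the heights of the discontinuities of $u$. It has the same discontinuities on $W$ as $u$, and each of its orbits meets them at most once. Lemma 1 contradicts (a).

**Step 4: descent to an interval.** Take $1\ne u_0\in N_{\rho_0}$. By Step 3, for some $i_0$ the periodic step function $\varphi(x)=u_0'(z_{i_0}+x)$ is nonconstant. Choose $\rho<\rho_0$ with $2\rho$ smaller than the least positive period of $\varphi$.

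For each $h$, the periodic step functions $x\mapsto\ell(z_i+x)_h$, $1\le i\le k$, agree on $\mathbb Z\alpha$ by (2). Hence they agree off a discrete set. Since $H$ is countable, $\Lambda(x)=\ell(z_i+x)$ is independent of $i$ outside a countable set of $x$. We ignore countable sets from now on.

If $\Lambda(x)=\Lambda(x')$, then (2) gives $\varphi(x+n\alpha)=\varphi(x'+n\alpha)$ for all $n$, so $x-x'$ is a period of $\varphi$. Thus $\Lambda$ is injective on $[-\rho,\rho]$.

For $u\in N_\rho$ and $|x|\le\rho$, write $u(z_i+x)=z_j+x'$ with $|x'|\le\rho$. By (2) and injectivity, $x'$ depends only on $u$ and $x$. Call it $\bar u(x)$. Then $u\mapsto\bar u$ is a homomorphism from $N_\rho$ to the piecewise isometries of $[-\rho,\rho]$, and $\bar u$ has the same derivatives as $u$. By Step 3,
$$\bar u\text{ reverses orientation somewhere whenever }u\ne1. \tag{3}$$
Conjugation by powers of $s$ translates $\bar u$ by a dense set of amounts, as long as the conjugate stays in $N_\rho$.

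**Step 5: removing the reversals.** Take $1\ne u\in N_{\rho/10}$ and put $f=\bar u$. All elements constructed below come from $N_\rho$.

Let $f_1$ be a translate of $f$ by slightly less than the diameter of its support. The two supports then meet in a short interval $O$. Both maps are isometries on $O$ and move it off itself.

Let $\tau$ exchange $O$ and $fO$ by means of $f$, and fix everything else. The maps $f$ and $\tau$ agree on the support of $f_1$, so
$$\gamma=ff_1f^{-1}f_1^{-1}=\tau\cdot f_1\tau f_1^{-1}.$$
This is a 3-cycle of the intervals $O,fO,f_1O$.

In the same way, take a translate $\gamma_1$ of $\gamma$ whose support meets that of $\gamma$ in a short interval $O'$. The group $\langle\gamma,\gamma_1\rangle$ acts as $A_5$ on the union of the five intervals $O',\gamma^{\pm1}O',\gamma_1^{\pm1}O'$. Elsewhere $\gamma$ and $\gamma_1$ have disjoint supports. So its commutator subgroup is a copy of $A_5$ supported on the five intervals.

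Transport the orientation of $O'$ to the five intervals. On at least three of them it has the same sign. A 3-cycle on those three is nontrivial and preserves orientation, contradicting (3). ∎

### Proof of Proposition 3

Let $s,t\in H$ be tidy. Cut $Y$ into finitely many arcs, each of which is an arc in one piece of $s$ and in one piece of $t$. Choose nonzero powers of $s$ and $t$ that rotate all their circles by less than $\varepsilon$. As observed in [DFG1], their commutator is the identity at distance more than $4\varepsilon$ from the ends of these arcs. By Lemma 4 it is trivial for small $\varepsilon$. So we may replace $s,t$ by commuting powers.

Suppose a circle $C$ of $s$ meets a circle $C'$ of $t$. The element $t$ permutes the circles of $s$, so some power of $t$ preserves $C$. Minimality gives $C'\subset C$, and by symmetry $C=C'$ as subsets of $Y$.

The half-points at which $t$ is singular for the projective structure of $C$ form a finite $s$-invariant set, so there are none. The half-points at which the identity map $C\to C'$ is singular then form a finite $t$-invariant set, so again there are none. Thus $C=C'$ as projective circles.

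Hence the circles of elements of $H$, with their projective structures, form a finite partition of $Y$. Each $h\in H$ maps a circle of $s$ isomorphically to a circle of $hsh^{-1}$. So $H$ acts by automorphisms on their disjoint union, and $\nu$ is bounded. ∎

## 5. Proofs of Theorem A and Corollary B

Put $U_H=\bigcup_{h\in H}U(h)$ and $D_H=\bigcup_{h\in H}D(h)$. Both sets are open and invariant.

**Lemma 5.** *If $H$ is countable, satisfies (a), and $U_H$ is closed, then $\nu$ is bounded on $H|_{U_H}$.*

*Proof.* By minimality, a circle meeting $D_H$ is contained in it. So $U_H\setminus D_H$ is a union of circles, and is open. Thus $D_H$ and $U_H\setminus D_H$ are both clopen. Apply Propositions 2 and 3. ∎

**Sufficiency in Theorem A.** Let $F$ be the set of half-points having a neighbourhood fixed pointwise by a finite-index subgroup of $H$. It is open, invariant and disjoint from $U_H$.

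Suppose $U_H\cup F\ne\bar X$, and take a minimal set $M$ in the complement. Each element of $H$ has a power that is the identity near $M$. By (b), $M$ is finite. The stabilizer of $z\in M$ has finite index, so it is finitely generated. Each of its generators has a germ of finite order at $z$, hence a trivial germ. So $z\in F$, a contradiction.

Therefore $\bar X=U_H\sqcup F$, with both parts clopen. By compactness, a finite-index subgroup acts trivially on $F$. Lemma 5 and (C1) show that $H$ is regularizable.

**Necessity.** Condition (a) is clear. Suppose that $H$ acts by automorphisms of a model and has a Burnside set $M$. Some component $C$ contains infinitely many points of $M$. Every element of the stabilizer of $C$ has a power fixing these points, hence acting trivially on $C$. The stabilizer is finitely generated, so by the remark after (C3) it acts on $C$ through a finite group. Then $M$ contains a finite orbit, a contradiction.

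**The last assertion.** We use the following theorem of Malicet and Militon [MM, Theorem 1.3]: a group of locally monotone homeomorphisms of a compact subset of $\mathbb R$ contains a nonabelian free group or preserves a probability measure.

Let $M$ be a Burnside set. Choose a countable dense $Q\subset X$ that contains $0$ and all singular points of elements of $H$, and whose set of half-points is $H$-invariant. Identify $x^+$ with $x^-$ for $x\notin Q$. The quotient of $\bar X$ is an ordered Cantor set, which embeds in $\mathbb R$, and $H$ acts on it by piecewise monotone homeomorphisms.

The image $M'$ of $M$ is infinite and minimal, and $H|_{M'}$ is torsion. So $M'$ carries an invariant probability measure $\mu$. By minimality $\mu$ has no atoms and has full support in $M'$. It projects to an atomless invariant measure on $X$.

The distribution function of $\mu$ turns $H|_{M'}$ faithfully into a group of interval exchanges with flips. That group embeds in IET by passing to the orientation double cover [C, §3.F]. ∎

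**Proof of Corollary B.** (1) A Burnside set would project to an infinite minimal subset of $X$. Collapsing its gaps would give a minimal action of a finitely generated torsion group on a circle. The orientation-preserving subgroup of such a group acts freely, so it is abelian by Hölder's theorem. The group is then finite, a contradiction.

(2) This follows from the last assertion of Theorem A.

(3) The invariant open set $U_H$ is nonempty, so $\bar X=U(h_1)\cup\dots\cup U(h_k)$ for some $h_i\in H$. By Lemma 5, $\nu$ is bounded on every countable subgroup containing the $h_i$. Hence it is bounded on $H$. ∎

## 6. Proof of Theorem C

The torsion mechanism is Nekrashevych's fragmentation of dihedral actions [Nek]. We use it through the count of traverses of Bartholdi, Nekrashevych and Zheng [BNZ]. The new ingredient is a realization with finitely many intervals. It is built from half-turns, like the Arnoux–Yoccoz map [AY].

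### The construction

Let $\lambda>1$ satisfy $\lambda^4=2\lambda^3+1$. Put $l_n=\lambda^{-n}$ and $d_n=\sum_{k\ge0}l_{n+3k}$. Then
$$l_n=2l_{n+1}+l_{n+4},\qquad d_n=l_n+d_{n+3}.$$
Summing the first identity over all indices from $n$ on gives
$$2(d_{n+1}+d_{n+2}+d_{n+3})=l_n+l_{n+1}+l_{n+2}+l_{n+3}. \tag{4}$$

In this section arcs are half-open. The *half-turn* of a finite union of arcs is obtained by concatenating them in cyclic order into a circle, and rotating that circle by half its length.

A *configuration of level $n$* is a circle divided into six consecutive *sectors* of lengths
$$d_{n+1},\ d_{n+2},\ d_{n+3},\ d_{n+1},\ d_{n+2},\ d_{n+3},$$
with the following additional data. The two sectors of length $d_k$ have *colour* $c_k=k\bmod3$. In one of them, chosen arbitrarily, the concentric arc of length $l_k$ is marked as a *leaf*. The complement of the three leaves is the *root*. By (4) it has length $l_n$.

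Let $a$ act by the half-turn on the root and by the half-turn on each leaf. Let $b$ be the half-turn of the whole circle. It exchanges the two sectors of each colour. For $c\in\mathbb Z/3$, let $b_c$ be the identity on the sectors of colour $c$, and equal to $b$ elsewhere. Then $V=\{1,b_0,b_1,b_2\}$ is a Klein four-group.

Fix a configuration of level $0$, and define
$$\Gamma=\langle a,b_0,b_1\rangle .$$
After rescaling the circle, this is a subgroup of IET.

### Renormalization

The *graph* of a configuration has the points of the circle as vertices. It has edges $\{x,ax\}$, labelled $a$, and edges $\{x,bx\}$, labelled by the colour of $x$. Every vertex has degree two.

In a configuration of level $n$, let $L$ be the leaf of length $l_{n+1}$. The arc $bL$ is concentric in a sector contained in the root. Let $N_-$ and $N_+$ be the arcs of length $l_{n+4}/2$ on either side of $bL$. They lie in the same sector, because $d_{n+1}>l_{n+1}+l_{n+4}$.

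The remainder $R$ of the root has length $l_n-l_{n+1}-l_{n+4}=l_{n+1}$. In cyclic order, the root consists of $N_-,\,bL,\,N_+,\,R$. So $a$ exchanges $N_-$ with $N_+$, and $bL$ with $R$.

Delete $L$ and $bL$, and close up the circle. The result is a configuration of level $n+1$, with root $R$ and new leaf $N_-\cup N_+$. Colours are unchanged. The new $b$ is the restriction of the old one, and the new $a$ agrees with the old one on the three leaves.

On $R$, the new $a$ is the old $ababa$. Indeed, $ba:R\to L$ preserves length and cyclic order, so it conjugates the half-turn of $R$ to that of $L$. Thus the old graph is obtained from the new one by subdividing each $a$-edge of the root into five edges.

Define words by
$$w_k=a\quad(-3\le k\le0),\qquad w_{n+1}=w_n\,c_{n+1}\,w_{n-3}\,c_{n+1}\,w_n .$$
By induction, the graph of level $0$ is obtained from the graph of level $n$ as follows. Each $a$-edge of the root is replaced by a path labelled $w_n$. Each $a$-edge of the leaf of length $l_k$ is replaced by a path labelled $w_{k-4}$.

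Each $w_n$ is a palindrome, and is a prefix and a suffix of $w_{n+1}$. Also $2^n\le|w_n|\le5^n$. We need two facts.

**(i)** *Every component of the graph of level $0$ is a bi-infinite line, along which copies of $w_n$ occur with gaps of length at most $|w_n|+2$.*

At level $n$, the map $b$ sends the leaves into the root. So at least one of any two consecutive $a$-edges belongs to the root. This gives the gap bound, and shows that every component contains arbitrarily long paths. The components are the $\Gamma$-orbits, so **$\Gamma$ is infinite**.

**(ii)** *The word $w_{n+6}$ contains $w_n\,c\,w_n$ for all three colours $c$.*

For $j=4,5,6$, the word $w_{n+j}$ begins with $w_{n+j-1}\,c_{n+j}\,w_{n+j-4}$, which contains $w_n\,c_{n+j}\,w_n$.

### Traverses

Fix a sequence $s_1,\dots,s_m$ in $\{a,b_0,b_1,b_2\}$. The *trajectory* of $x$ is the sequence of points $s_t\cdots s_1x$, $0\le t\le m$.

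Consider a segment of the graph whose label $w$ begins and ends with $a$. A *traverse* of it is a time interval during which some trajectory passes from its initial to its terminal vertex, staying in its interior in between. The number $F(w)$ of traverses depends only on $w$ and the fixed sequence, and $F(w)\le m$.

If $w$ is a subword of $w'$, then $F(w')\le F(w)$. Indeed, each traverse of the longer segment contains a traverse of the shorter one. The latter determines the former, because a trajectory is determined by its position at any one time.

**Lemma 6.** $F(w_{6k})\le(2/3)^km$.

*Proof.* Put $w=w_n$. Every traverse of $wcw$ begins with a traverse of $w$. We show that a given traverse of $w$ extends in this way for at most two colours $c$.

Take four copies of the segment $w$, indexed by $V$. Let $V$ permute their four terminal vertices by multiplication of the indices. At interior vertices the generators move as prescribed by the labels. Since $w$ is a palindrome, identifying indices modulo $\{1,b_c\}$ gives exactly the segment $wcw$, with the correct moves.

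Start at the initial vertex of copy $1$, at the starting time of the given traverse. Follow the sequence until the walk next reaches an initial vertex, say that of copy $\epsilon$. If this never happens, no colour gives a traverse. Otherwise, the projection of this walk is a traverse of $wcw$ exactly when $\epsilon\notin\{1,b_c\}$. This fails for at least one $c$.

Hence $\sum_cF(wcw)\le2F(w)$. By (ii), $F(w_{n+6})\le\frac23F(w_n)$. ∎

### Torsion

Let $g$ be given by a word of length $r$. Choose $k$ with $(2/3)^kr<1/2$. By Lemma 6, the word $g^N$ has fewer than $N/2$ traverses of $w_{6k}$.

If some $g^{N_0}$ had a traverse, shifting time by multiples of $r$ would give at least $N-N_0$ traverses for $g^N$. This is impossible for large $N$. So no power of $g$ has a traverse.

As $w_{6k}$ is a palindrome, no trajectory crosses a copy of it in either direction. By (i), the orbits of $g$ have bounded size. So **$g$ has finite order**.

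Being an infinite finitely generated torsion group, $\Gamma$ is not regularizable, by the remark after (C3).

### Singularities and growth

Let $\Delta$ be the finite set of discontinuities of $a,b_0,b_1,b_2$. If $g=s_m\cdots s_1$ is singular at $x$, then the trajectory of $x$ visits $\Delta$.

By (i), each $p\in\Delta$ lies between two copies of $w_{6k}$, within a segment of length $O(5^{6k})$. A trajectory visiting $p$ either starts in this segment or traverses one of the two copies. By Lemma 6,
$$\nu(g)=O\big(5^{6k}+(2/3)^km\big),$$
uniformly in $k$ and $m$. Choosing $k$ to balance the two terms gives
$$\nu(g)=O(m^\beta),\qquad \beta=\frac{\log 5^6}{\log(3\cdot5^6/2)}<1 .$$

An element of length at most $m$ is determined by its discontinuities and by its translation amounts between them. All these numbers lie in a ball of radius $O(m)$ in a fixed finitely generated abelian group. Such a ball has polynomial size. So the ball of radius $m$ in $\Gamma$ has at most $\exp(O(m^\beta\log m))$ elements.

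The growth of $\Gamma$ is not polynomial, by Gromov's theorem [Gr], since finitely generated virtually nilpotent torsion groups are finite. Thus $\Gamma$ has intermediate growth. ∎
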